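\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}\newcommand{\DD}{\mathbb D}\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\sS}{\mathscr S}\newcommand{\sM}{\mathscr M}\newcommand{\sZ}{\mathscr Z}
\newcommand{\sY}{\mathscr Y}\newcommand{\sV}{\mathscr V}\newcommand{\sD}{\mathscr D}
\newcommand{\g}{\mathfrak g}\newcommand{\fS}{\mathfrak S}\newcommand{\BT}{\mathrm{BT}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
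\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Frob}{Frob}

\title[Compatibility at every hyperspecial prime]{Projective integral models of Shimura varieties and compatibility of $F$-isocrystals at every hyperspecial prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Huryn, Kedlaya, Klevdal and Patrikis proved that the canonical $\ell$-adic local systems on a superrigid Shimura variety are compatible with a logarithmic $F$-isocrystal, outside an unspecified finite set of primes. We prove this at every prime of hyperspecial level, for Shimura varieties of every type. To do so we show that toroidal compactifications have smooth projective integral models at all such primes. The main tools are a maximum principle for the Hodge--Tate period map and the contraction of discs by Hecke operators.
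\end{abstract}
\maketitle

\section{Introduction}

Langlands predicted that a Shimura variety has good reduction wherever its level is hyperspecial, and Milne \cite{Mil} made this precise by asking for a smooth model with an extension property. The special fiber should carry $\ell$-adic local systems and an $F$-isocrystal with the same Frobenius conjugacy classes, as it would if it parametrized motives. In the abelian type case such models and compatibilities are obtained from abelian varieties \cite{Kis10,Kis17}, and so are good compactifications of the models; see \cite{FC,Mad}.

For the other Shimura varieties, Klevdal and Patrikis \cite{KP} proved that the adjoint $\ell$-adic local systems are compatible. Huryn, Kedlaya, Klevdal and Patrikis \cite{HKKP} constructed a logarithmic $F$-isocrystal on the reduction of a toroidal compactification and added it to the compatible system. Patrikis \cite{Pat} passed from $G^{\rm ad}$ to $G$. Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY} showed that the underlying models are canonical, and \cite{MY} also treats all odd hyperspecial primes in the pre-abelian case. For the exceptional types, all of these works obtain their models by spreading out, so they lose a finite set of primes over which one has no control. We remove that loss.

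Let $(G,X)$ be a Shimura datum with reflex field $E$, such that $Z_G(\Q)$ is discrete in $Z_G(\mathbb A_f)$. Let $p$ be any prime and $v\mid p$ a place of $E$. Let $K=K_pK^p$, with $K_p$ hyperspecial and $K^p\subset G(\mathbb A_f^p)$ neat. Put $S=\mathrm{Sh}_K(G,X)_{E_v}$, and let $\rho_\ell$ be its canonical $G(\Q_\ell)$-local system. Let $\bar S$ be a smooth projective toroidal compactification whose boundary $D$ has strict normal crossings. Here is a short form of Theorems \ref{thm:model} and \ref{thm:main}.

\begin{thm}\label{thm:intro}
The pair $(\bar S,D)$ extends to a smooth projective $\cO_{E_v}$-scheme $\bar\sS$ with a relative strict normal crossings divisor $\sD$. The complement $\sS=\bar\sS\setminus\sD$ is an integral canonical model, and $\rho_\ell$ extends over it for all $\ell\ne p$.

The special fiber of $(\bar\sS,\sD)$ carries a logarithmic $G$-$F$-isocrystal $\cE$ associated to $\rho_p$. For every representation $\xi$ of $G$, every closed point $x$ of the special fiber of $\sS$ and every $\ell\neq p$, the linearized Frobenius of $x^*\cE(\xi)$ and $\xi\rho_\ell(\Frob_x)$ have the same characteristic polynomial, and it has rational coefficients.
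\end{thm}

\begin{rmk}
There is no condition on the real rank, and $p=2$ is allowed. Some condition on $K_p$ is needed, since $X_0(p)$ has bad reduction when its genus is positive. We prove nothing about levels that are not hyperspecial.
\end{rmk}

Theorem \ref{thm:model}(1) and the base change theorem for relative normal crossings divisors give the following.

\begin{cor}
For $\ell\ne p$, the Galois representations $H^i(S_{\bar E_v},\xi\rho_\ell)$ and $H^i_c(S_{\bar E_v},\xi\rho_\ell)$ are unramified. If $F/E_v$ is finite, $y\in S(F)$, and $\rho_{\ell,y}$ is potentially unramified for one $\ell\ne p$, then it is unramified for all $\ell\neq p$, the representation $\rho_{p,y}$ is crystalline, and all their Frobenius polynomials are rational and equal.
\end{cor}

\subsection{Strategy of proof and overview}
We find the residue discs of $\bar\sS$ inside the generic fiber and then glue them.

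Near a crystalline point, $S$ is formally isomorphic to the deformation disc of an aperture, the group-theoretic substitute for a $p$-divisible group used in \cite{MY}. We show in \S\ref{s:discs} that this isomorphism is given by bounded power series. At ordinary points this follows from a form of Dwork's trick. A maximum principle, modeled on the local maximum modulus principle of Rossi and Basener in complex analysis, reduces the general case to that one.

In \S\ref{s:open} we descend the discs to an unramified base, algebraize them and glue them in the manner of \cite{FC}. Compatibility spreads from canonical lifts, which are special points. That Hecke operators force canonical lifts to be special is an idea of \cite{BST}; see also \cite{MY}.

At the boundary (\S\ref{s:boundary}), a Hecke operator at $\ell$ pushes points into the cusps. This bounds the denominators of Fourier--Jacobi expansions, and averages of Hecke translates take the place of degeneration data. Projectivity (\S\ref{s:proj}) comes from Hasse invariants and a version of Raynaud's trick for families with constant $p$-torsion. Background is in \S\ref{s:back} and the precise statements are in \S\ref{s:statement}.

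\section{Background on apertures and de Rham local systems}\label{s:back}

Let $\cG/\Z_p$ be reductive, with generic fiber $G$, Lie algebra $\g$ and $K_p=\cG(\Z_p)$. Fix a minuscule conjugacy class of cocharacters. Its field of definition $E_v$ is unramified, with integers $\cO$ and residue field $\kappa$. Put $k=\bar\kappa$, $W=W(k)$ and $L=W[1/p]$. The letter $k'$ denotes an algebraically closed extension of $k$.

Choose a Borel pair of $\cG$ and a representative $\mu$ through its torus. Let $P$ be the stabilizer of the Hodge filtration of $\mu$, and $d=\dim G/P$. We arrange that the opposite parabolic $P^-$ contains the Borel subgroup. Let $\nu$ be the sum of the Galois conjugates of $\mu$, with the sign that makes it dominant. Its parabolic $P_\nu$ is the intersection of the conjugates of $P^-$, and $\mu$ is central in its centralizer $M_\nu$.

\subsection{Apertures}
Let $\BT=\varprojlim\BT_n$ be the stack of $(\cG,\mu)$-apertures \cite{GM}. We use the following facts; \cite{MY} is a general reference.

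\begin{enumerate}
\item[(A1)] $\BT$ is formally smooth over $\cO$. An aperture over a $p$-complete ring $R$ has an \'etale realization, which is a $K_p$-local system on $\Spec R[1/p]$, and a filtered de Rham realization. Its lifts along square-zero thickenings correspond to lifts of the filtration. Thus a map from a smooth formal scheme to $\BT$ is formally smooth, or formally \'etale, exactly when its Kodaira--Spencer map is surjective, or bijective. This theory is functorial in the group and applies also to $P_\nu$ \cite{GM}.

A point $x\in\BT(k')$ has a universal deformation over $R_x\cong W(k')[[t_1,\dots,t_d]]$. We write $\LL_x$ for its \'etale realization and $\DD_x$ for the associated open polydisc.

\item[(A2)] On normal flat formal schemes the \'etale realization is fully faithful \cite[Theorem L]{MY}.

\item[(A3)] Let $\Spf R$ be smooth over $\cO_F$, where $F$ is discretely valued with perfect residue field. \'Etale realizations are crystalline, and $D_{\rm dR}$ recovers the de Rham realization. Conversely, a crystalline $K_p$-local system of type $\mu$ gives, locally, a $\cG$-torsor on the complement of $V(p,u)$ in the Breuil--Kisin prism, with a Frobenius of relative position $\mu$. It comes from an aperture if this torsor extends, which is so over a dense open subset of $\Spf R$ \cite{GR,IKY1,IKY2}.

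\item[(A4)] A local system on the generic fiber of such an $\Spf R$ is crystalline if it is so at the generic points of the special fiber \cite{Moon}, or at all classical points in the tube of a dense open subset \cite[Theorem 1.1, Remark 1.2]{GY}.

\item[(A5)] Let $x_0$ be the aperture induced from the torus. A point of $\BT(k')$ is \emph{ordinary} if it is isomorphic to $x_0$. Equivalently its Newton point is maximal, or its image under the smooth map from $\BT_{1,\kappa}$ to $G$-zips lies in the dense open stratum. We center $\DD_{x_0}$ at the canonical lift, which is also induced from the torus. The center is fixed by $\Aut(x_0)=M_\nu(\Z_p)$, and inertia acts there through the norm of $\mu$ and local class field theory \cite{Wor}, \cite[\S7]{MY}.

\item[(A6)] On perfect schemes, $\BT$ is the limit of the stacks $[\cG_n/H_n]$ of truncated displays \cite{GM}. The first of these is the stack of $G$-zips, and the groups $\cG_n$ and $H_n$ grow by vector groups. All stabilizers have unipotent identity component, by \cite[Theorem 8.1]{PWZ}. In the limit they become compact $p$-adic Lie groups.
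\end{enumerate}

The next proof adapts the purity argument of Vasiu and Zink \cite{VZ}.

\begin{prop}\label{purity}
On a smooth formal scheme over $\cO$ or $W$, every crystalline $K_p$-local system of type $\mu$ comes from an aperture.
\end{prop}

\begin{proof}
Choose $\cG\subset\mathrm{GL}_n$. As $\mathrm{GL}_n/\cG$ is affine, it suffices to show that the reflexive extension of the vector bundle in (A3) is locally free. Suppose $z$ is a generic point of the locus where it is not. Sending suitable toric coordinates $T_i$ to $[T_i(z)](1+t_i)$ for $i\le m$ and to $[T_i(z)]$ for $i>m$ gives a Frobenius-equivariant flat local map from the local ring of the prism at $z$ to $\fS=W(k')[[t_1,\dots,t_m,u]]$, whose closed fiber is a point. So it suffices to trivialize any $\cG$-torsor on the punctured spectrum of $\fS$ with a Frobenius of relative position $\mu$ along $u=p$.

This is clear for $m=0$. For $m\ge2$ the torsor is trivial on $t_m=0$ by induction. That punctured spectrum has $H^1(\cO)=0$, so the trivialization lifts formally, and it algebraizes by the local Lefschetz theorem.

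Let $m=1$. By the same theorem it is enough to find compatible trivializations modulo $p^n$. One exists modulo $p$. Given one modulo $p^n$, Frobenius defines a $W_n[[t]]$-point of the affine Grassmannian. It lies in the closed cell of $\mu$ after inverting $t$, hence everywhere. So the Frobenius matrix lifts to some $b\in\cG(\fS)\mu(u-p)\cG(\fS)$.

Put $\bar\fS=k'[[t,u]]$, $H=H^2_{(t,u)}(\bar\fS)$, $\mathfrak l=\g\otimes\bar\fS$ and $\mathfrak l'=\Ad(b)\mathfrak l$. Lift the trivialization modulo $p^{n+1}$ on $t\ne0$ and on $u\neq0$. The transition function gives the obstruction $c\in\mathfrak l\otimes H$. On $t\ne0$ Frobenius is $(1+p^n\alpha)b$, and $\alpha\in(\mathfrak l+\mathfrak l')[1/t]$ because the relative position is still $\mu$. Comparison on the overlap shows that $c=\Ad(b)\varphi(c)$ in $(\mathfrak l+\mathfrak l')\otimes H$.

Since $\mu$ is minuscule, $u(\mathfrak l+\mathfrak l')\subset\mathfrak l'$. Hence $I=\mathrm{Ann}(c)$ kills $u\varphi(c)$, that is, $uI\subset I^{[p]}$. If $c\ne0$, comparing orders of vanishing forces $p=2$ and $I=(a,a'^{\,j})$ for regular parameters $a,a'$. But $ua,\,ua'^{\,j}\in(a^2,a'^{\,2j})$ implies $u\in(a,a')^2$, which is false. So $c=0$.
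\end{proof}

\begin{lem}\label{contract}
If $x$ is ordinary, there is an endomorphism $\Phi$ of $\DD_x$ with $|\Phi(t)|\le\max(|p|,|t|)\,|t|$ and $\Phi^*\LL_x[1/p]\cong\LL_x[1/p]$.
\end{lem}

\begin{proof}
By (A1), $R_x$ is also the deformation ring of $x$ as a $P_\nu$-aperture. Conjugation by $\nu(p)$ is an endomorphism of $P_\nu$ over $\Z_p$ that is the identity on $M_\nu$. Pushing out along it defines $\Phi$. It fixes the center, and its derivative vanishes modulo $p$ because conjugation by $\nu(p)$ kills the unipotent radical modulo $p$.
\end{proof}

\subsection{Frames and the Fargues--Fontaine curve}
Let $\cB$ be the v-stack over $E_v$ of $G$-bundles on the Fargues--Fontaine curve with a trivialization of the fiber at the untilt. The group $G$ acts on the trivialization. The standard filtration on that fiber defines a modification of the bundle. Let $\cN\to\cB$ classify $K_p$-local systems giving rise to the modified bundle. This map is separated and \'etale \cite[\S22.6]{SW}. Moreover $\cN$ is a $P$-torsor over $[\mathcal F\ell/K_p]$, where $\mathcal F\ell=G/P^-$ is the Hodge--Tate flag variety.

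A de Rham $K_p$-local system of type $\mu$ on a smooth rigid space $Y$ defines a map $Y\to[\mathcal F\ell/K_p]$ \cite[\S\S2.5--2.6]{PR}. The pullback of $\cN$ is the torsor of \emph{frames}, meaning trivializations of $D_{\rm dR}$ that make the filtration standard. A frame has a connection form with values in $\g$. Likewise an aperture over $R$ with a frame defines a map $\mathrm{Spd}\,R[1/p]\to\cN$.

\begin{lem}\label{shimizu}
Let $Y$ be an open polydisc over a complete discretely valued field $F$ with perfect residue field. Suppose given a de Rham local system of type $\mu$ on $Y$, and a frame with connection form $g^{-1}dg$ for some $g\colon Y\to G^{\rm an}$. Then on every closed subdisc over $C=\widehat{\bar F}$, the map to $\cB$ is $y\mapsto\beta\cdot g(y)$ for a point $\beta\in\cB(C)$.
\end{lem}

\begin{proof}
A closed subdisc lies in a rigid torus inside $Y$. Shimizu \cite[\S7]{Shi} proves that a de Rham local system $\mathbb V$ on a rigid torus with a full set of horizontal sections becomes horizontal semistable over a finite extension of $F$. So there is a tensor isomorphism $\mathbb V\otimes\mathbb B_{\rm st}\cong\mathbb V_0\otimes\mathbb B_{\rm st}$ with the fiber at the origin. It commutes with $\varphi$, $N$ and the geometric fundamental group, and it induces parallel transport on $D_{\rm dR}$. Its part with $\varphi=1$ and $N=0$ identifies the bundles away from the untilt, and parallel transport identifies their $\mathbb B^+_{\rm dR}$-lattices.
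\end{proof}

As $\cN\to\cB$ is separated and \'etale, two maps to $\cN$ of this form, with the same $g$, are isomorphic as soon as they are isomorphic at one point.

\section{Statement of main theorem}\label{s:statement}

\subsection{The Shimura variety}
Keep the notation of the introduction, with $\bar S$ attached to a smooth projective cone decomposition \cite{AMRT,Pink}. For the sake of induction we allow $X$ to be a finite cover of a conjugacy class, as in \cite{Pink}; this affects none of the arguments. Put $\omega=\Omega^d_{\bar S}(\log D)$. It is pulled back from an ample bundle on the minimal compactification, and $\omega^n(-D')$ is ample for some $n$ and some effective $D'$ supported on $D$. We need two classical facts.

\begin{enumerate}
\item[(G1)] The monodromy of $\rho_\ell$ on a punctured arc centered on $D$ is infinite. A rational map from a regular noetherian $E_v$-scheme to $S$ is a morphism if the pullback of $\rho_\ell$ is unramified in codimension one. (Popescu's theorem reduces this to the extension of period maps on smooth varieties; compare \cite[\S2]{BST}.)
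\item[(G2)] Given a map to $S$ from the complement of a normal crossings divisor in a smooth variety, the locus where it extends to $\bar S$ is a union of connected strata. Indeed extension depends only on the cone of local monodromies \cite[III, \S7]{AMRT}.
\end{enumerate}

\subsection{The torsor of frames}
Let $\LL$ be the canonical $K_p$-local system on $S$. It is de Rham, and we let $\mu$ be its type. Its filtered connection is the automorphic one, compatibly with the canonical extensions to $\bar S$ \cite[Theorem 5.3.1]{DLLZ}. Let $\cT\subset\bar\cT$ be the torsors of frames over $S\subset\bar S$.

By the Kodaira--Spencer isomorphism, the connection form identifies the logarithmic tangent bundle of $\bar\cT$ with $\g$. So $\g$ acts on $\bar\cT$ by vector fields, preserving the ideal $\mathfrak c\subset\cO(\bar\cT)$ of functions that vanish over $D$. Sections of $\omega^n(-D)$ lie in $\mathfrak c$. Hence $\cT$ is covered by affine opens with coordinate rings $\mathfrak c[1/f]$, $f\in\mathfrak c$.

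\begin{lem}\label{bounded}
The preimage in $\cT^{\rm an}$ of a quasi-compact open $\Omega\subset\cN$ lies in a quasi-compact subset of $\bar\cT^{\rm an}$.
\end{lem}

\begin{proof}
Cover $\bar S^{\rm an}$ by finitely many toric charts $U$, and let $\tilde U$ be the affinoid perfectoid obtained by extracting all roots of the coordinates. Over $\tilde U$ the sheaf $\cO\mathbb B^+_{{\rm dR},\log}$ is a power series ring over $\mathbb B^+_{\rm dR}$. Set the variables equal to zero in the filtered comparison isomorphism for local systems with unipotent boundary monodromy \cite[\S\S2.3, 3.4]{DLLZ}. This extends the map to $[\mathcal F\ell/K_p]$ over all of $\tilde U$ and identifies the pullbacks of $\cN$ and $\bar\cT$. The preimage of $\Omega$ in this pullback is quasi-compact.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:model}
The pair $(\bar S,D)$ extends to a smooth projective $\cO$-scheme $\bar\sS$ with a relative strict normal crossings divisor $\sD$. The scheme $\sS=\bar\sS\setminus\sD$ has the following properties, for any $\ell\ne p$.
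\begin{enumerate}
\item The $K^p$-torsor on $S$ extends over $\sS$. For $F/E_v$ finite, a point $y\in S(F)$ lies in $\sS(\cO_F)$ if and only if $\rho_{\ell,y}$ is potentially unramified.
\item Let $\sY\to\Spec\cO$ be a regular morphism of noetherian schemes. A rational map from $\sY$ to $S$ extends to $\sY\to\sS$ if the pullback of $\rho_\ell$ is unramified on $\sY$.
\item There is a formally \'etale map $\widehat\sS\to\BT$ with \'etale realization $\LL$.
\end{enumerate}
\end{thm}

Properties (1) and (2) determine $\sS$ and show that the prime-to-$p$ Hecke correspondences extend to it. By (3), $\LL$ is associated to a convergent $G$-$F$-isocrystal $\cE$ on $\sS_\kappa$.

\begin{thm}\label{thm:main}
The $G$-$F$-isocrystal $\cE$ is overconvergent, and it extends to a logarithmic $G$-$F$-isocrystal on $(\bar\sS_\kappa,\sD_\kappa)$ with nilpotent residues. At every closed point of $\sS_\kappa$, the Frobenius classes of $\cE$ and of all the $\rho_\ell$, $\ell\ne p$, define one and the same point of $(G/\!/G)(\Q)$.
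\end{thm}

\section{Residue discs}\label{s:discs}

Fix $x\in\BT(k')$. A \emph{uniformization} of $x$ over a finite extension $F$ of $W(k')[1/p]$ is an $F$-morphism $\phi\colon\Spec(R_x\otimes F)\to S_F$ with an isomorphism $\iota\colon\phi^*\LL\cong\LL_x$. By Kodaira--Spencer, $\phi$ is \'etale on $\DD_{x,F}$.

\begin{thm}\label{unif}
Let $y\in S(F)$ and $t\in\DD_x(F)$. Every isomorphism $\LL_y\cong\LL_{x,t}$ extends uniquely to a uniformization over $F$ with $\phi(t)=y$.
\end{thm}

By (A3), every crystalline point of $S(F)$ thus lies on a uniformization over $F$. Uniqueness is part of the next lemma.

\begin{lem}\label{unique}
\begin{enumerate}
\item Let $\psi_1,\psi_2$ be maps to $S$ from a connected smooth rigid space over $F$, and let $\psi_1^*\LL\cong\psi_2^*\LL$. If the maps agree at a classical point where the isomorphism is the identity, then they are equal.
\item If uniformizations of $x_1,x_2$ satisfy $\phi_1(t_1)=\phi_2(t_2)$, they differ by an isomorphism $x_1\cong x_2$ carrying $t_1$ to $t_2$.
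\end{enumerate}
\end{lem}

\begin{proof}
(1) Locally the maps lift to $\cT$ with the same pullback of the connection form. This form trivializes the tangent bundle, so the lifts have the same Taylor series. (2) By (A2) the apertures at $t_1$ and $t_2$ are isomorphic. Reduce this isomorphism and apply (1).
\end{proof}

Fix a frame $e$ over $R_x$, and give $R_x$ the $p$-adic topology. Then $\mathrm{Spd}(R_x[1/p],R_x)$ is quasi-compact, so its image lies in a quasi-compact open $\Omega\subset\cN$. Let $\cT_\Omega$ be the preimage of $\Omega$. For $f\in\mathfrak c$ let $\|f\|$ be the supremum of $|f|$ on $\cT_\Omega$; it is finite by Lemma \ref{bounded}.

Let $C$ be any complete algebraically closed extension of $W(k')[1/p]$. A \emph{lift} of a subspace $Y\subset\DD_{x,C}$ is a map $Y\to\cT_C$ over $\cN$. It is \emph{horizontal} if it respects connection forms. Changing the frame changes lifts by the action of $P$.

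\subsection{Ordinary discs}

\begin{lem}\label{local}
There is a closed polydisc $\DD'\subset\DD_x$ about the origin such that, for all $C$, every lift of a point of $\DD'(C)$ extends to a horizontal lift of $\DD'_C$.
\end{lem}

\begin{proof}
Let $G_\epsilon\subset G^{\rm an}$ be a subgroup that is a small closed polydisc; we shrink it finitely many times. By Lemma \ref{bounded}, the vector fields exponentiate to a map $\cT_\Omega\times G_\epsilon\to\cT$. Let $\alpha$ be its composite with $\cT\to\cN$. Since $\cN\to\cB$ is separated and \'etale and $\Omega$ is quasi-compact, the action on $\cB$ lifts to $\Omega\times G_\epsilon\to\cN$. This gives a second map $\beta\colon\cT_\Omega\times G_\epsilon\to\cN$.

We claim that the identification of $\alpha$ with $\beta$ along $\cT_\Omega\times1$ extends. By Lemma \ref{shimizu}, after one shrinking it extends over $\tau\times G_\epsilon$ for every classical $\tau$. Let $U\subset\cT_\Omega$ be affinoid, and let $I_n\to U\times G_\epsilon$ be the finite \'etale space of isomorphisms between the two local systems modulo $p^n$. Its section over $U\times1$ extends formally. A power-bounded function on $I_n$ pulls back to a power series in the coordinates of $G_\epsilon$ with coefficients in $\cO(U)$. These coefficients have absolute value at most $1$ at classical points, hence everywhere. So the section converges on every smaller polydisc, independently of $n$ and $U$. The resulting isomorphism of local systems respects Hodge--Tate filtrations and frames, since this is a closed condition that holds over the classical points. This proves the claim.

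Choose $\DD'$ so that the connection form of $e$ is $g^{-1}dg$ on a larger disc, with $g$ valued in $G_\epsilon$. If $\tau$ lifts $t$, then $t'\mapsto\tau g(t)^{-1}g(t')$ is horizontal. It is a lift by the claim and Lemma \ref{shimizu}.
\end{proof}

\begin{lem}\label{dwork}
If $x$ is ordinary, every lift of a point $t\in\DD_x(C)$ extends to a horizontal lift of $\DD_{x,C}$.
\end{lem}

\begin{proof}
Given a map $Y\to\cT$ and another $K_p$-lattice in the pullback of $\LL[1/p]$, Hecke translation at $p$ gives a new map $Y\to\cT$ inducing that lattice. This operation is invertible and preserves connection forms. Let $Y\ni t$ be a closed subdisc, and choose $m$ with $\Phi^m(Y)\subset\DD'$, using Lemma \ref{contract}. Translate the lift of $t$ to a lift of $\Phi^m(t)$, extend it by Lemma \ref{local}, pull it back to $Y$ and translate back. The lifts so obtained agree as $Y$ grows.
\end{proof}

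\subsection{A maximum principle}
Here topological statements refer to Berkovich spaces. For a quasi-compact $Y$ over $\mathrm{Spd}\,R_x[1/p]$, put $Z_Y=Y\times_\cN\cT$. It is the closed subspace of the profinite cover $\mathrm{Isom}(\LL_x,\LL)\to Y\times S$ on which the two Hodge--Tate filtrations agree. If $h\in\cO(Y)\otimes\mathfrak c$ and $c>0$, then $\{|h|\ge c\}\subset Z_Y$ is compact, by Lemma \ref{bounded} and the vanishing of $h$ over $D$.

\begin{lem}\label{max}
Let $\BB$ be a closed one-dimensional disc over $C$ mapping to $\DD_x$, and let $h\in\cO(\BB)\otimes\mathfrak c$ be nonzero somewhere on $Z_\BB$. Then $|h|$ attains its maximum on $Z_\BB$ over the Gauss point of $\BB$.
\end{lem}

\begin{proof}
Each point of $\BB\times S$ not over the Gauss point lies in the interior of a small strictly affinoid domain $V$, of dimension $d+1$. Take an affinoid perfectoid profinite \'etale cover $\tilde V=\varprojlim V_i$ of $\mathrm{Isom}(\LL_x,\LL)|_V$ that trivializes the local systems. Shrink $V$ until $\tilde V$ is a finite disjoint union of pieces on which the two maps to $\mathcal F\ell$ either never agree or land in one affine chart. Then the preimage $\tilde Z\subset\tilde V$ of $Z_\BB$ is the zero set of a $d$-tuple $\gamma$ of functions.

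We claim that every function $h'$ on $\tilde Z$ has $|h'(z)|\le\sup|h'|$ for all $z\in\tilde Z$, where the supremum is taken over the boundary $\partial V$. Suppose instead that this supremum is less than $c<|h'(z)|$. As $\tilde Z$ is the limit of the Weierstrass domains $|\gamma|\le\epsilon$, we may assume $h'\in\cO(\tilde V)$. By compactness, $|h'|<c$ on the part of $\{|\gamma|\le\epsilon\}$ over $\partial V$, for some $\epsilon$. Approximate $h'$ and $\gamma$ by functions on some $V_i$, to within less than $c$ and $\epsilon$, and extend scalars so that $z$ is rational. The fiber of $\gamma$ through $z$ in $V_i$ has positive dimension at $z$. By the usual maximum principle it contains a point over $\partial V$ where $|h'|>c$. This contradiction proves the claim.

Let $Z$ be the image of $Z_\BB$ in $\BB\times\cT$, and let $Z_0\subset Z$ be the compact set where $|h|$ is maximal. Suppose that $Z_0$ avoids the Gauss point. The absolute values of elements of $\cO(\BB)\otimes\mathfrak c$ define the topology of $Z$. So $Z_0$ is covered by finitely many open sets, each lying over the interior of some $V$, and all defined by inequalities on finitely many $|h_1|,\dots,|h_m|$.

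Let $Z_j\subset Z_{j-1}$ be the set where $|h_j|$ is maximal, discarding $h_j$ if it vanishes on $Z_{j-1}$. Every $|h_j|$ is constant on $Z_m$, so $Z_m$ lies in one of the open sets, say $O$. For $n_0\gg n_1\gg\dots\gg n_m$, the function $h^{n_0}h_1^{n_1}\cdots h_m^{n_m}$ is strictly larger on $Z_m$ than its supremum on $Z\setminus O$. This contradicts the claim.
\end{proof}

\subsection{Proof of Theorem \ref{unif}}
Write the connection form of $e$ as $\sum A_i\,dt_i$, with $A_i\in\g\otimes R_x$. The operators $\nabla_i=\partial_i+A_i$ on $R_x[1/p]\otimes\mathfrak c$ commute. If $\tau$ lifts $t$, the horizontal formal map $\hat\phi$ with $\hat\phi(t)=\tau$ is given by
\[
\hat\phi^*f(t+T)=\sum_n f_n(t,\tau)\,T^n,\qquad f_n=\nabla^nf/n!\,.
\]
We show that $c=|f_n(t,\tau)|$ is at most $\|f\|$. We may assume $c>0$.

For $\rho<1$ close to $1$, apply Lemma \ref{max} to the disc of radius $\rho$ through $t$ in a generic direction. It gives a point with $|f_n|\ge c$ over the Gauss norm of polyradius $\rho$ on $R_x$. Let $\rho\to1$. By compactness of $\{|f_n|\ge c\}$, we obtain a $C$-point $(\eta,\tau')$ with $|f_n(\eta,\tau')|\ge c$, where $\eta$ induces the $p$-adic norm on $R_x$.

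Let $k''$ be an algebraic closure of $\Frac(R_x/p)$. After a choice of $p$-power roots of the $t_i$, the map $\eta$ factors through $W(k'')$. Taylor expansion at $\eta$ is a homomorphism $R_x\to W(k'')[[T]]$. By (A1) it identifies the target with $R_{x'}$, where $x'\in\BT(k'')$ is the generic fiber modulo $p$ of the universal deformation. By (A5), $x'$ is ordinary. So Lemma \ref{dwork} extends $\tau'$ to a horizontal map $\DD_{x',C}\to\cT_\Omega$. Cauchy's inequality gives $c\le|f_n(\eta,\tau')|\le\|f\|$.

Now let $\tau\in\cT(F)$ be the frame over $y$ that corresponds to $e(t)$. We have shown that $\hat\phi^*\mathfrak c\subset R_x\otimes F$, so $\hat\phi$ is a rational map on $\Spec(R_x\otimes F)$. The same holds at every level $K_pK'^p$ with $K'^p\subset K^p$, over a finite extension of $F$. Thus the pullback of $\rho_\ell$ is unramified, and by (G1) we get a morphism $\phi$ to $S$. The rational horizontal isomorphism of de Rham torsors has no poles, since both connections are regular. They are trivial on $\DD_x$ because $\LL_x$ is crystalline.

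By Lemma \ref{shimizu}, the given isomorphism at $t$ extends to $\phi^*\LL\cong\LL_x$ over $\DD_{x,C}$. It descends to $F$ by uniqueness. Modulo $p^n$ it is a section of a finite \'etale cover of $\Spec(R_x\otimes F)$, so it is given by bounded functions and is algebraic. \qed

\section{Proof of the main theorem: the open Shimura variety}\label{s:open}

Fix $\ell\ne p$. A point of $S$ over a complete discretely valued field is \emph{good} if $\rho_\ell$ has finite image on its inertia group. The level is \emph{small} if $\rho_\ell$ takes values in a torsion-free pro-$\ell$ group.

\subsection{Good points}

\begin{lem}\label{good}
\begin{enumerate}
\item Suppose the level is small. Let $F$ be discretely valued, let $\cO_F\to R$ be a regular homomorphism with connected special fiber, and let $\psi\in S(R[1/p])$. If one point of $R$ over a complete discrete valuation ring dominating $\cO_F$ is good, then $\psi^*\rho_\ell$ is unramified on $R$.
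\item The good points lie in a quasi-compact subset of $S^{\rm an}$.
\item A good point over a finite extension of $E_v$ is potentially crystalline.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Abhyankar's lemma, inertia along the special fiber acts through $\Z_\ell(1)$, and the inertia group of any point maps onto an open subgroup of it.

(2) Assume the level small. Choose an alteration of $(\bar S,D)$ that extends to a projective strictly semistable pair \cite{dJ}. In each of finitely many charts, let $q_i$ define the horizontal components over $D$ and let $u_j$ define the vertical components. Inertia at a point acts through a multiple of $\sum v(q_i)N_i+\sum v(u_j)N_j'$, where $N_i,N_j'$ are the logarithms of monodromy. The $v(u_j)$ are bounded. By (G1), no nontrivial nonnegative rational combination of the $N_i$ vanishes. So the rational polyhedron where the sum vanishes is bounded.

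(3) We may assume that $\rho=\rho_{p,y}$ is semistable over $F$. Its monodromy operator is an element $N\in D_{\rm st}(\g)$ with $\varphi N=p^{-1}N$. It is killed by $\mathrm{ad}\,N$, and it lies in $\mathrm{Fil}^{-1}$ because $\mu$ is minuscule. So it comes from a Galois map $\Q_p(1)\to\g$. The monodromy filtration of the corresponding nilpotent element is therefore Galois stable, with crystalline graded pieces.

Let $\lambda$ be a cocharacter splitting this filtration. After enlarging $F$, all the $\lambda(p)^m\rho\lambda(p)^{-m}$, $m\geq0$, take values in $K_p$, and they converge to a crystalline representation. They are the representations at Hecke translates $y_m\in S(F)$ of $y$, which are good. By (2), a subsequence converges to a point of $S(F)$, which is crystalline by Krasner's lemma. By Theorem \ref{unif} all nearby points are crystalline. Hence so is some $y_m$, and so is $y$.
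\end{proof}

Uniformizations lift to small level over a finite extension, by Theorem \ref{unif}. So if one classical point of a uniformization is good, all are. We then call the uniformization good.

\begin{prop}\label{ordinary}
Let $(\phi,\iota)$ be a good uniformization of $x_0$ over a finite extension $F$ of $L$. Then $y=\phi(0)$ is a special point, $(\phi,\iota)$ is defined over $L$, and $\phi$ is injective. Let $\tilde y$ be a lift of $y$ to infinite level given at $p$ by $\iota$. Then the image of $p$ under the reciprocity map of $E_v$ sends $\tilde y$ to $\tilde y\nu(p)^{\pm1}$, with a sign depending only on conventions.
\end{prop}

\begin{proof}
Let $\Sigma\subset S(F)$ be the set of points where $\LL$ is isomorphic to $\LL_{x_0,0}$. It is closed by Krasner's lemma. It is discrete: each of its points is the center of a uniformization, and by (A2) and (A5) no other point of the disc has this representation. Write $F=F_0L$ with $F_0/E_v$ finite. The unramified Galois group of $F_0$ acts continuously on $\Sigma$, so after enlarging $F_0$ we have $y\in S(F_0)$.

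The Galois image at $\tilde y$ centralizes the image of inertia, by (A5), and hence centralizes $\mu$ and $\nu$. So the translates $\tilde y\nu(p)^m$ define good points of $\Sigma\cap S(F_0)$. There are finitely many of these by Lemma \ref{good}(2). Thus one of these translates, say $[h,a]$, is fixed by an element whose $p$-component is $\gamma_p=\nu(p)^nk_p$, with $n\ne0$ and $k_p\in K_p$.

This element is conjugate under $a$ to some $\gamma\in G(\Q)$ fixing $h$. So $\gamma$ centralizes the Mumford--Tate group $H$ of $h$. Transport $H$ to $G_{\Q_p}$ by $a_p$. By functoriality of canonical models, the Hodge--Tate cocharacter $\mu$ at $\tilde y$ factors through $H$ and is $H$-conjugate to $\mu_h^{\pm1}$. Hence $\gamma_p$ centralizes $\mu$, and $k_p\in M_\nu(\Z_p)$. Then $\Ad\gamma_p$ has no eigenvalue $1$ outside $\mathrm{Lie}\,M_\nu$, so $H\subset M_\nu$. Therefore $\mu_h$ is central in $H$, and $H$ is a torus.

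The field of definition of $\mu_h$ completes to $E_v$. By the reciprocity law for special points, $E_v^\times$ acts on $\tilde y$ through the norm of $\mu^{\pm1}$, placed at $p$. This gives the last assertion. It also shows that $(y,\iota_0)$ is defined over $L$, and then so is $(\phi,\iota)$ by uniqueness. Finally, suppose $\phi(t)=\phi(t')$. Lemma \ref{unique} gives $g\in\Aut(x_0)$ with $\phi g=\phi$ and $gt=t'$. As $g$ fixes $0$ and $\phi$ is \'etale, $g$ acts trivially.
\end{proof}

In particular, a good point over a finite extension of $L$ that is potentially crystalline and ordinary is crystalline.

\subsection{Gluing}
Let $Y$ be $S$ or $\bar S$. Suppose given a class of \emph{discs} $\phi\colon\Spec W[[t_1,\dots,t_d]][1/p]\to Y_L$, \'etale at all classical points. Assume that whenever $\phi_1(t_1)=\phi_2(t_2)$, the two discs differ by a $W$-isomorphism carrying $t_1$ to $t_2$.

A smooth $\cO$-scheme $\sY$ with a map $\sY[1/p]\to Y$ is \emph{adapted} if its completion at every $k$-point maps to a disc, over $W$ and compatibly with the maps to $Y$. It is a \emph{chart} if these maps are isomorphisms and $\sY[1/p]\to Y$ is \'etale.

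\begin{lem}\label{glue}
The charts form an \'etale atlas of a smooth separated Deligne--Mumford stack with generic fiber $Y$. It is an algebraic space where the discs are injective. An adapted scheme maps to this stack if each of its discs occurs in a chart.
\end{lem}

\begin{proof}
Let $\sY$ be adapted and $\sV$ a chart. Let $\mathscr R$ be the normalization of $\sY\times_\cO\sV$ in $\sY[1/p]\times_Y\sV[1/p]$. A $k$-point of $\mathscr R$ over $(y,x)$ lifts to a finite extension of $W$. By hypothesis this lift lies on the graph of a map $\widehat\sY_y\to\widehat\sV_x$ over $Y$. By dimension, the generic fiber of the graph is a component of the pullback of $\mathscr R[1/p]$. The graph is regular, so it is the completion of $\mathscr R$.

Hence $\mathscr R\to\sY$ is \'etale, and its image contains $y$ when the disc of $y$ occurs in $\sV$. As $\sY$ and $\sV$ run through the charts, normality extends the groupoid structure from the generic fiber. We get an \'etale groupoid with finite diagonal, and the assertions follow.
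\end{proof}

Take as discs the good uniformizations over $L$, which is allowed by Lemma \ref{unique}. Call the resulting stack $\sS$.

A smooth $\sY$ is adapted exactly when all its classical integral points are good and crystalline. Indeed, it then carries an aperture by (A4) and Proposition \ref{purity}, and Theorem \ref{unif} and Lemma \ref{unique} give the maps to discs. If the Kodaira--Spencer map is surjective at a closed point, a suitable $d$-dimensional slice through that point is a chart. By (A2), the apertures on charts glue to a formally \'etale map $\widehat\sS\to\BT$.

\begin{prop}\label{descent}
Let $(\phi,\iota)$ be a good uniformization of $x\in\BT(k)$ over a finite extension $F/L$. Then it is defined over $L$, and it occurs in a chart.
\end{prop}

\begin{proof}
We may assume that the level is small and that $F/L$ is Galois, with uniformizer $\pi$. Let $O'$ be the completion of $R_x$ at $(p)$.

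\emph{Step 1: approximation.} The $t_i$ form a $p$-basis of the residue field of $O'$. So every element of $O'/p^n$ is a polynomial in the $t_i$ and in $p^n$-th powers. Hence any finite subset of $O'/p^n$ comes from a formally smooth $W$-algebra $R$, topologically of finite type, with a map $R\to O'$ that is injective modulo $p$. We freely shrink $\Spf R$.

By Hensel's lemma there are such an $R$ and a point $\psi\in S(R\otimes F)$ whose image in $S(O'\otimes F)$ is as close to $\phi$ as we like. By the inverse function theorem this image is $\phi(t+T)$, with $T\in(\pi O'\otimes\cO_F)^d$. It is crystalline, ordinary and good. By Lemma \ref{good}(1), all classical points of $\psi$ are good.

\emph{Step 2: an aperture on $R\otimes\cO_F$.} At the generic point of the special fiber, $\psi^*\LL$ is potentially semistable \cite{Mor}. Its monodromy operator vanishes, because it does so over $O'\otimes F$. Apply Epp's theorem and (A4). After shrinking, $\psi^*\LL$ becomes crystalline on a finite cover that is smooth over a finite extension of $\cO_F$. Its Newton point is ordinary at the generic points, hence everywhere after shrinking again.

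By Proposition \ref{ordinary} all classical points of $\psi$ are crystalline. By (A4) and (A3), we may therefore assume that $\psi^*\LL$ comes from an aperture $\mathfrak a$ over $R\otimes\cO_F$. By (A2), its pullback to $O'/p$ is that of the universal deformation. So we may also assume its Kodaira--Spencer map surjective.

\emph{Step 3: descent.} Lift $\mathfrak a\bmod\pi$ to an aperture $\mathfrak a'$ over $R$. By formal smoothness, an automorphism of $R\otimes\cO_F$ that is trivial modulo $\pi$ carries $\mathfrak a$ to $\mathfrak a'\otimes\cO_F$. Compose $\psi$ with it. At each $W$-point of $R$, the map $\psi$ and the isomorphism of local systems are now the values of a good ordinary uniformization at an $L$-point. By Proposition \ref{ordinary} they are Galois invariant. These points are Zariski dense, so $\psi$ and the isomorphism descend to $L$.

As $\psi$ is smooth, any sufficiently close map differs from it by an automorphism of $R$. So by Elkik's approximation theorem we may take $R$ and $\psi$ to come from a smooth $\cO$-scheme. This scheme is adapted with surjective Kodaira--Spencer map, so it maps to $\sS$.

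Form $x'$ and $R_x\subset R_{x'}$ as in the proof of Theorem \ref{unif}. The pullback $\phi'$ of $\phi$ is a uniformization of $x'$ through $\phi(t+T)$. The completion of a chart at the reduction of that point is another, and it is defined over $W(k'')[1/p]$. By Lemma \ref{unique} the two are isomorphic. Hence $(\phi,\iota)$ is defined over $L$, and $\phi$ extends to a map $\Spec R_x[1/h]\to\sS$ for some $h\notin pR_x$.

\emph{Step 4: the chart.} The descent just proved holds at all levels prime to $p$. So every cover in the $K^p$-tower splits over every disc, and therefore extends to a finite \'etale cover of $\sS$.

By Popescu's theorem, $R_x$ is a filtered colimit of smooth $\cO$-algebras $R$. For one of them, with connected special fiber, our maps descend to $\Spec R[1/p]\to S$ and $\Spec R[1/h]\to\sS$. Purity of the branch locus and (A4) show that $\Spec R$ is adapted. By (A2) its aperture pulls back to the universal one on $R_x$. So its Kodaira--Spencer map is surjective at the image of the closed point, and a slice is the required chart.
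\end{proof}

It follows that every adapted scheme maps to $\sS$. We do not yet know that $\sS$ has trivial stabilizers; this will follow from compatibility.

\subsection{Overconvergence and compatibility}

\begin{prop}\label{compat}
Let $Y\to\sS_\kappa$ be a smooth map from an affine scheme. On $Y$, the isocrystal $\cE$ is overconvergent and has the same Frobenius classes as every $\rho_{\ell'}$, $\ell'\ne p$. These classes are rational, and $\Ad\rho_\ell$ is pure of weight zero.
\end{prop}

\begin{proof}
The ordinary locus is dense, and it is an algebraic space by Proposition \ref{ordinary}. Let $\sV$ be an affine chart whose special fiber is a dense open subscheme of it.

On each residue disc of $\sV$ the aperture reduces to $P_\nu\subset P^-$. So the Hodge--Tate period map over the tube of $\sV$ lands in the profinite set $K_p/P_\nu(\Z_p)$, and it reduces $\LL$ to $P_\nu(\Z_p)$. Hecke translation by $\nu(p)^{-1}$ then defines a map $\Phi$ from this tube to $S$. It is given by a section of a finite \'etale cover of $\sV[1/p]$. So it is algebraic on the generic fiber of an \'etale neighborhood of $\sV_\kappa$. With respect to $\Phi$ this neighborhood is adapted, so $\Phi$ extends to a map to $\sS$.

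By Proposition \ref{ordinary}, $\Phi$ acts on $k$-points as the $|\kappa|$-power Frobenius or as its inverse. If $d>0$ the inverse is not a morphism, and if $d=0$ overconvergence is automatic. Thus $\Phi$ gives a Frobenius lift on the henselization of $\sV$, and hence on its weak completion.

Hecke equivariance identifies the automorphic connection with its pullback by $\Phi$, algebraically. So this connection defines an overconvergent isocrystal on $\sV_\kappa$ that admits a Frobenius structure. On such isocrystals, restriction to convergent isocrystals is fully faithful \cite[Corollary 5.7]{DE}. Hence the crystalline Frobenius is overconvergent too. Finally, a convergent $F$-isocrystal on a smooth variety that is overconvergent on a dense open subset is overconvergent \cite[Proposition 5.3.7]{Ked07}.

At an ordinary closed point, the center of the disc is special. Its Frobenius classes, including the crystalline one, are those of a single element of $G(\Q)$ that fixes a point of $X$. This is the last lemma of \cite[\S5]{HKKP}, whose proof needs only that the $\rho_{\ell'}$ are unramified at the point. Such an element has adjoint eigenvalues of absolute value one. Compatibility of lisse sheaves and overconvergent $F$-isocrystals, with respect to every identification of the coefficient fields, extends from a dense open subset to the whole variety, and so does purity \cite[\S3]{Ked22}.
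\end{proof}

\subsection{Proof of Theorem \ref{thm:model}(1)--(3)}
Let $g$ be an automorphism of a point of $\sS_\kappa$, both defined over a finite field with Frobenius $\sigma$. For $n\ge1$, twisting by $g$ gives a point over the extension of degree $n$ whose Frobenius is $g\sigma^n$. It lifts to a smooth cover without extension of the field \cite[Th\'eor\`eme 6.3]{LMB}.

By Proposition \ref{compat}, the trace of $g\sigma^n$ is the same in all realizations for $n\ge1$. These traces satisfy a linear recurrence with nonzero roots, so the same holds for $n=0$. Hence the element of $K^p$ defined by $g$ has the same eigenvalues at all $\ell'$, and they are roots of unity. By neatness they equal $1$. So $g$ acts trivially on the isocrystal, hence on the aperture, hence on the disc, and $g=1$.

Thus $\sS$ is a separated algebraic space and the discs are injective. Now (1) follows from Lemma \ref{good}(3), Theorem \ref{unif} and Proposition \ref{descent}, and we have already seen (3).

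For (2), use (G1) to extend the map over $\sY[1/p]$. \'Etale locally we may pass to small level. Popescu's theorem and Lemma \ref{good}(1) reduce us to smooth $\sY$, which is adapted by (1).

Finally $\sS$ is of finite type. At small level, take a weak N\'eron model of a bounded set containing the good points. Its good components form a smooth scheme of finite type, which maps to $\sS$ surjectively on $W$-points. By (2), $\sS$ does not depend on $\ell$.

\section{Proof of the main theorem: the boundary}\label{s:boundary}

\subsection{Mixed Shimura varieties}
We recall Pink's description of the boundary \cite[Chapters 4, 6, 7, 12]{Pink}; see also \cite[\S2.1]{Mad}. A stratum $Z$ of $D$ comes from a parabolic subgroup $\mathsf P$, a cone $\sigma$ and an element of $G(\mathbb A_f)$, which we suppress by conjugating $K$. There is a normal subgroup $Q\subset\mathsf P$ containing the unipotent radical $\mathsf W$, with reductive quotient $G_h$. A cocharacter $w$ of $Q$ defines $\mathsf P$ and has weights $1$ and $2$ on $\mathrm{Lie}\,\mathsf W$. Let $\mathsf U$ be the part of weight $2$. Up to a fixed central cocharacter of $G$, $w$ splits the monodromy filtration of every element of the interior of $\sigma$.

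The mixed Shimura variety of $Q$ at level $K_Q=K\cap Q(\mathbb A_f)$ is a tower $M\to A\to S_h$. Here $S_h$ is a Shimura variety for $G_h$, $A$ is a torsor under an abelian scheme, and $M$ is a torsor under a split torus. The cone defines a torus embedding $M(\sigma)$ with closed stratum $Z$. There is an isomorphism $u$ from the completion of $M(\sigma)$ along $Z$ to that of $\bar S$. It lifts to the towers, compatibly with the Hecke action of $Q$.

We take $w$ integral at $p$. Then $S_h$ satisfies our assumptions, so it has a model $\sS_h$. We also choose $\ell$ so that $K_\ell$ is a hyperspecial direct factor of $K$ and $w$ is integral at $\ell$, for each of the finitely many strata. Translation by $w(\ell)^{-1}\in Q(\Q_\ell)$ then defines a finite \'etale map
\[
\Lambda\colon M\to M.
\]
It covers multiplication by $\ell$ on the abelian scheme and by $\ell^2$ on the torus, and it extends to a finite map of $M(\sigma)$. The $\ell$-\emph{tower} is the limit obtained by shrinking the level at $\ell$.

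\begin{lem}\label{mixed}
The tower $M\to A\to S_h$ extends to a tower $\sM\to\mathscr A\to\sS_h$ of the same kind. The covers of level prime to $p$ extend to finite \'etale covers of $\sM$, and $\sM$ has the extension property of Theorem \ref{thm:model}(2) with respect to its $\ell$-tower.
\end{lem}

\begin{proof}
Suppose first that $K_Q$ is a semidirect product with respect to $w$. Then $M\to S_h$ has a zero section. The abelian scheme extends, by the criterion of N\'eron--Ogg--Shafarevich and purity \cite{VZ}. The torus torsor, rigidified along the zero section, extends uniquely. Transition maps prime to $p$ between such levels are built from \'etale covers of $\sS_h$ and isogenies prime to $p$, so they are \'etale. A general $K_Q$ lies between two such levels with the same $p$-component, and we take the intermediate cover.

A rational map on which the $\ell$-tower is unramified extends to $\sS_h$. It then extends to $\mathscr A$ by Weil's extension theorem. At a point of codimension one it lifts through every $\Lambda^m$ over the strict henselization. So its torus coordinates have infinitely $\ell$-divisible valuations, and they are units.
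\end{proof}

Let $\sZ\subset\sM(\sigma)$ be the closed stratum. For $z\in\sZ(k)$, the complete local ring of $\sM(\sigma)_W$ is $R_z=W[[t,q_1,\dots,q_s]]$, where $q=q_1\cdots q_s$ defines the boundary.

A \emph{form} is a section of some $\omega^n$ on the compactification at a finite level of the $\ell$-tower, over $L$. It is \emph{integral} if it extends over the corresponding \'etale cover of $\sS$. Every form has an integral nonzero multiple, and $G(\Q_\ell)$ preserves integral forms. A form has a Fourier--Jacobi expansion $u^*f=\sum_Tf_T$, where $f_T$ is a section of $\omega_M^n$, at the same level, of weight $T$ under the subtorus spanned by $\sigma$.

\subsection{Boundary discs}

\begin{prop}\label{FJ}
For each form $f$, the $f_T$ have bounded denominators on $\sM$. The map $u$ comes from morphisms $\phi_z\colon\Spec R_z[1/p]\to\bar S$ that are \'etale at all classical points and satisfy $\phi_z^*D=V(q)$. They extend to maps $\Spec R_z[1/q]\to\sS$.
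\end{prop}

\begin{proof}
Let $V$ be the generic fiber of a small dense affine open subset of $\widehat\sZ$, and let $V(\rho)=V\times\{|q_i|\le\rho\}\subset M(\sigma)^{\rm an}$. Take leading terms of $u$ in local coordinates. For small $r$ this gives an analytic map $u_0\colon V(r)\to\bar S$ that formally equals $u\circ\alpha$, where $\alpha$ is the identity on $V$ and $\alpha^*q_i/q_i\equiv1$ modulo $I=(q_1,\dots,q_s)$.

The automorphism $\alpha$ lifts to the Kummer \'etale covers, so $u_0$ lifts formally to an equivariant map $\tilde u_0$ of $\ell$-towers. After shrinking $r$, this lift converges at a fixed finite level whose kernel is pro-$\ell$. Beyond that level no shrinking is needed, because a Kummer \'etale $\Z/\ell$-cover of a relative polydisc is trivial if it is formally trivial at the center.

Given $\rho<1$, take $m$ with $\rho^{\ell^{2m}}\le r$. After shrinking $V$, the formula $\tilde a\mapsto\tilde u_0(\tilde a\,w(\ell)^{-m})\,w(\ell)^m$ defines an analytic map $u_m$ from $V(\rho)\setminus V(q)$ to $S$, with a lift to the towers. Formally $u_m=u\circ\alpha_m$, where $\alpha_m$ is the lift of $\alpha$ through $\Lambda^m$. Hence $u_m^*f\equiv u^*f$ modulo $\Lambda^{m*}I\subset I^{\ell^{2m}}$.

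On each member of a finite affinoid cover of the compactification, $f=g\cdot(d\log x_1\wedge\dots\wedge d\log x_d)^n$ with $|g|\le c(f)$. At a Gauss point of $V(\rho)$, the coordinate derivations of $V$ and the $q_i\partial/\partial q_i$ do not increase absolute values. So $|u_m^*f|\le c(f)$ there, measured against an integral generator of $\omega_\sM^n$. (This is the monotonicity of Temkin's K\"ahler seminorm.) Letting $m\to\infty$ and then $\rho\to1$ gives $|f_T|\le c(f)$.

Thus $u$ is a rational map $\phi_z$ on $\Spec R_z$, and it lifts to the $\ell$-tower after adjoining $\ell$-power roots of the $q_i$. By Theorem \ref{thm:model}(2) it extends to $\Spec R_z[1/q]\to\sS$.

As $u$ is a formal isomorphism, $\phi_z$ is defined and \'etale along the closed stratum of $\Spec R_z[1/p]$, and hence at the generic point of every stratum. Write $R_z$ as a colimit of smooth $\cO[q_1,\dots,q_s]$-algebras and apply (G2). This shows that $\phi_z$ is a morphism to $\bar S$, with $\phi_z^*D=V(q)$.

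A power of $\Lambda$ moves any classical point with $q\neq0$ arbitrarily close to a compact subset of $Z$. The maps $\phi_z$ intertwine $\Lambda$ with a Hecke correspondence, so they are \'etale wherever $q\ne0$. Their Jacobians therefore vanish on no divisor.
\end{proof}

\begin{lem}\label{average}
Fix a connected component of the $\ell$-tower of $M_L$.
\begin{enumerate}
\item If $f$ is integral, each $f_T$ is a $(q_i)$-adic limit of expansions of integral forms, all of which are subseries of $u^*f$.
\item At any finite level, let $h$ be a torus eigenfunction on $M(\sigma)$ that is regular at $\zeta\in Z$. Then $h=f_T/g_{T_0}$ for forms $f,g$ of equal weight, where $g_{T_0}$ is a monomial times a unit at $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $\mathsf U(\Q_\ell)$ acts through $\ell$-power torsion points of the tori. Let $\mathsf U'\subset\mathsf U$ be the span of $\sigma$. Then $\mathsf U'(\Q_\ell)$ acts on $f_T$ by a character $\chi_T$ with values in $W^\times$. The average of $\chi_T(a)^{-1}\,a\cdot f$ over $a\in\ell^{-m}\mathsf U'(\Z_\ell)$ is integral, since $\ell\ne p$. Its expansion is the sum of the $f_{T'}$ with $T'\equiv T$ modulo $\ell^m$.

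(2) Let $g$ generate a high power of the ample bundle $\omega^n(-D')$ at $\zeta$, and let $g_{T_0}$ be its leading term. Choose $f$ so that $u^*(f/g)$ approximates $h$ to high order, and compare leading terms.
\end{proof}

\begin{prop}\label{mapping}
\begin{enumerate}
\item Let $R'=W[[t',q_1',\dots,q'_{s'}]]$ and $q'=\prod q_j'$. Let $\psi\colon\Spec R'[1/p]\to\bar S$ satisfy $\psi^{-1}D=V(q')\neq\emptyset$, and let $\psi^*\rho_\ell$ be unramified on $R'[1/q']$. Then $\psi=\phi_z\circ c$ for some $z$ and some local map $c\colon\Spec R'\to\Spec R_z$.
\item The differential of $\phi_z\colon\Spec R_z[1/q]\to\sS$ is invertible at the prime $(p)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The locus where all $q_j'$ vanish maps to one stratum $Z$. Along it, $c=u^{-1}\psi$ is a formal map to $M(\sigma)$. By Abhyankar's lemma, $\psi$ lifts to a map $\tilde\psi$ to the $\ell$-tower over $R'_\infty=R'[q_j'^{\,1/\ell^\infty}]$. We may choose it to correspond to a lift $\tilde c$ of $c$.

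By Theorem \ref{thm:model}(2), $\psi$ extends to $\Spec R'[1/q']\to\sS$. So $\psi^*\omega$ is defined outside codimension two, and it is trivial. Integral forms then pull back to elements of $R'_\infty$. By Lemma \ref{average}(1), the series $\tilde c^*f_T$ lie in $R'_\infty$ too.

By Lemma \ref{average}(2), $c$ is therefore a rational map on $\Spec R'$, and it lifts to the $\ell$-tower of $M$ over $\Frac R'_\infty$. Lemma \ref{mixed} extends it to $\Spec R'[1/q']\to\sM$. Its composite with $\sM\to\mathscr A$ is regular at the primes $(q_j')$, so it extends over $R'$ by the same argument. The coordinates $q_i$ pull back to units times nonconstant monomials in the $q_j'$. So $c$ maps $\Spec R'$ to $\sM(\sigma)$ and the closed point to some $z\in\sZ(k)$. The identity $\psi=\phi_z\circ c$ holds because it holds formally.

(2) Let $O'$ be the completed strict henselization of $R_z$ at $(p)$. The completion of $\sS_{O'}$ along the section $\phi_z$ is $\Spf O'[[X_1,\dots,X_d]]$. In characteristic zero $\phi_z$ is \'etale, so inverting it gives a Taylor map $\tau\colon R_z\to O'[1/p][[X]]$. This map extends to sections of $\omega^n$ and to $\ell$-power roots of the $q_i$. It sends integral forms into $O'[[X]]$.

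Each coefficient of $\tau$ is a differential operator with coefficients in $\Frac R_z$. So the set of series on which it is $p$-integral is $(q_i)$-adically closed. By Lemma \ref{average}, $\tau$ therefore sends the function field of the $\ell$-tower of $M$ into $\Frac O'[[X]]$. By Lemma \ref{mixed}, $\tau$ comes from a morphism $\Spec O'[[X]]\to\sM$. So the inverse of the differential of $\phi_z$ is integral.
\end{proof}

\begin{prop}\label{bijection}
The boundary discs $\phi_z$ are injective and pairwise disjoint, and they contain no good classical point. Every point of $S$ over a finite extension $F$ of $E_v$ that is not good lies on one of them.
\end{prop}

\begin{proof}
Write $\phi$ for the union of the $\phi_z$, and $\tilde\phi$ for its lift to the $\ell$-towers.

Let $y\in S(F)$ have monodromy operator $N\ne0$ at a lift $\tilde y$. Choose a cocharacter $w_N$ that is integral at $\ell$ and splits the monodromy filtration, with the same central factor as $w$. Put $\Lambda y=\tilde y\,w_N(\ell)^{-1}K$. This is independent of the choices and lies in $S(F)$. The monodromy of $\phi(a)$ is a multiple of $\sum v(q_i(a))N_i$, which lies in the interior of $\sigma$. So $\phi(a)$ is not good, and $\Lambda\phi(a)=\phi(\Lambda a)$.

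\emph{Injectivity.} As $\phi$ is \'etale, it suffices to treat an equality $\phi(a)=\phi(a')$ in $S(F)$. Along a subsequence, $\Lambda^ja$ and $\Lambda^ja'$ converge to points of the closed strata. These limits agree in $\bar S$, so they coincide. Since $\phi$ is locally injective, $\Lambda^ja=\Lambda^ja'$ for some $j$.

So lifts satisfy $\tilde a'=\tilde a g$, with $g\in w(\ell)^{-j}K_{Q,\ell}\,w(\ell)^j$, and $\tilde\phi(\tilde a)g=\tilde\phi(\tilde a)g'$ with $g'\in K_\ell$. The element $gg'^{-1}$ fixes $\tilde\phi(\tilde a)$, so it preserves the monodromy filtration. Hence $g'\in\mathsf P(\Z_\ell)\subset w(\ell)^{-j}K_\ell w(\ell)^j$. The last group acts freely by neatness, so $g=g'$ and $a=a'$.

\emph{Surjectivity.} Enlarge $F$ so that inertia acts unipotently at $y$. The monodromy of $\Lambda^my$ tends to zero $\ell$-adically. Let $\zeta\in\bar S(F)$ be a limit point of this sequence. At each finite level of the $\ell$-tower, almost all $\Lambda^my$ lift over a fixed unramified extension of $F$. Hence so does $\zeta$.

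If $\zeta$ were in $S$, it would be good. Then so would all nearby points be, which is false. So $\zeta$ lies in a stratum $Z$. Its image in $S_h$ is good, and its torus coordinates have infinitely $\ell$-divisible valuations. Thus $\zeta\in\sZ(\cO_F)$, and $\Lambda^my=\phi(a)$ for some $m$ and $a$.

Two integral splittings of the monodromy filtration are conjugate under $\mathsf W(\Z_\ell)$. So for suitable lifts $\tilde y=\tilde\phi(\tilde a)\,w(\ell)^m=\tilde\phi(\tilde a\,w(\ell)^m)$. The point $\tilde a\,w(\ell)^m$ lies over a preimage of $a$ under $\Lambda^m$, which is again in the tube of $\sZ$.
\end{proof}

\subsection{Construction of $\bar\sS$}
By Proposition \ref{bijection} we can apply Lemma \ref{glue} to $\bar S$, using the discs of \S\ref{s:open} together with the $\phi_z$. We get a smooth separated algebraic space $\bar\sS\supset\sS$.

We show that every $\phi_z$ occurs in a chart. By Popescu's theorem, the maps of Proposition \ref{FJ} descend to a smooth $\cO[q_1,\dots,q_s]$-algebra. Its spectrum is adapted by Proposition \ref{mapping}(1). At the image of $z$, its map to the disc has a section. Take a slice $\sV$, with connected special fiber, on which this map is an isomorphism.

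After shrinking, $\sV[1/p]\to\bar S$ is \'etale. By Proposition \ref{mapping}(2), $\sV[1/q]\to\sS$ is \'etale at the generic point of the special fiber. So at any $k$-point of $\sV$, the Jacobian of the map to its disc is a unit both after inverting $p$ and at $(p)$. It is thus a unit, and $\sV$ is a chart.

The charts show that the closure $\sD$ of $D$ is a relative strict normal crossings divisor with complement $\sS$ and strata $\sZ$. In particular $\bar\sS$ is of finite type.

It is also proper. Each closed point of the special fiber of a flat Nagata compactification is the reduction of a point of $S$ over a finite extension of $E_v$. That point extends to $\bar\sS$ by Theorem \ref{thm:model}(1) and Proposition \ref{bijection}.

Finally, Proposition \ref{mapping}(1) and Lemma \ref{glue} give a mapping property.
\begin{enumerate}
\item[(M)] Let $\sY$ be smooth over $\cO$, and let $\sY^\circ$ be the complement of a relative normal crossings divisor. Compatible maps $\sY^\circ\to\sS$ and $\sY[1/p]\to\bar S$ extend to $\sY\to\bar\sS$.
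\end{enumerate}

\section{Proof of the main theorem: projectivity}\label{s:proj}

Write $\omega=\bigotimes\omega_i$ according to the $\Q$-simple factors of $G^{\rm ad}$. These line bundles are defined on $\bar S$ and, through the aperture, on $\sS$. So they extend to $\bar\sS$. By (M), the Hecke correspondences at $\ell$ extend after refining cones. They preserve the $\omega_i$, since they do so outside codimension two.

The character defining $\omega_i$ takes a single nonzero absolute value on each orbit of coroots under the Weyl and Galois groups. By \cite{GK} there are therefore Hasse invariants for every $p$. That is, on the closure of each zip stratum of the $i$-th factor, a power of $\omega_i$ has a section that is nonzero exactly on the stratum.

A subset of $\sS_k$ is \emph{stable} if it is closed and stable under the Hecke correspondences at $\ell$.

\begin{lem}\label{nopole}
Let $Y$ be stable, and let $\gamma\colon\Spec k[[s]]\to\bar\sS_k$ be an arc with generic point in $Y$. Then a Hecke-invariant section of $\bigotimes\omega_i^{n_i}$ on $Y$ has no pole along $\gamma$, and a Hecke-equivariant finite \'etale cover of $Y$ is tame along $\gamma$.
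\end{lem}

\begin{proof}
Along all arcs, the order of the pole and the discriminant of the cover are bounded by a constant times the order of contact with $\sD$. We may assume that $\gamma$ meets $\sD$, and so lifts to some $R_z$. Pull it back through $\Lambda^m$, over $k[[s']]$ with $s=s'^{\,\ell^{2m}}$. This gives a Hecke translate of $\gamma$ with the same order of contact. Its pole order and Swan conductor are those of $\gamma$ multiplied by $\ell^{2m}$. Let $m\to\infty$.
\end{proof}

\begin{lem}\label{raynaud}
A stable set $Y$ contained in one zip stratum is finite.
\end{lem}

\begin{proof}
We may assume that the Hecke correspondences permute the components of $Y$ transitively. Suppose that $Y^{\rm perf}$ maps to a single point of $[\cG_n/H_n]$. By (A6), the closure of its image at the next level is $[V/H']$, where $V$ is affine and $H'$ has unipotent identity component.

An invariant function on $V$ gives a Hecke-invariant function on $Y^{\rm perf}$. This has no poles by Lemma \ref{nopole}, so it is constant. For a unipotent group acting on an affine variety, rational invariants are quotients of regular ones, and orbits are closed. By Rosenlicht's theorem $V$ is therefore one orbit. By induction, the aperture is fiberwise isomorphic to a single $x$. It becomes constant on a Hecke-equivariant torsor over $Y^{\rm perf}$ under the profinite group $\Aut(x)$.

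Suppose that $Y$ contains a closed curve, with normalization $Y'$. Let $\tilde Y$ be a connected component of the torsor over $Y'^{\,\rm perf}$.

Assume first that $Y'$ is complete. We lift it as Caraiani and Scholze lift Igusa varieties \cite{CS}. By Theorem \ref{thm:model}(3), a lift of $x$ to $W$ determines a map $W(\tilde Y)\to\widehat\sS$, and $\omega$ is trivial along it. Since $H^0(W(\tilde Y),\cO)=W$, all forms pull back to constants. Forms separate the points of $S$, so all $k$-points of $\tilde Y$ lift to the same point. This is absurd.

Assume now that $Y'$ is not complete, and descend it to a finite field. The Newton polygon of $\cE(\g)$ is constant on $Y'$. Up to constant twists, the graded pieces of its slope filtration correspond to $p$-adic representations that become geometrically trivial on $\tilde Y$. By Lemma \ref{nopole} they are tame, so they have finite local monodromy. After passing to a finite cover of $Y'$, the graded pieces extend to the complete curve.

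Their sum has an $\ell$-adic companion on the complete curve \cite{Abe}. By Proposition \ref{compat}, the semisimplification of $\Ad\rho_\ell$ is then unramified at the punctures. But $\Ad\rho_\ell$ is pure, hence geometrically semisimple, and it has infinite monodromy at each puncture by \S\ref{s:boundary}. This is a contradiction.
\end{proof}

We need one more fact about a stratum. The closure of $Z$ is a toroidal compactification of a mixed Shimura variety over $S_h$. After blowing up strata it maps to a toroidal compactification $\bar S_h$ \cite[Chapters 6, 7]{Pink}. By (M), the corresponding blow-up of the closure of $\sZ$ maps to $\bar\sS_h$.

Restrict characters to $G_h$, and use again that their nonzero values on coroots are constant along orbits. We see that, as a $\Q$-line bundle, each $\omega_i$ is pulled back from a nonnegative combination of the bundles $\omega_{h,j}$ of $\bar\sS_h$, and that $\omega$ is pulled back from a strictly positive one. It is enough to check this on generic fibers, since the spaces are smooth over $\cO$.

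\begin{prop}\label{big}
Each $\omega_i$ is nef on $\bar\sS_k$, and $\omega$ is big on every subvariety meeting $\sS_k$.
\end{prop}

\begin{proof}
On a curve in the boundary, $\omega_i$ has nonnegative degree by the preceding paragraph and induction on $d$. On any other curve, the Hasse invariant of its generic stratum is a nonzero section, and it has no poles by Lemma \ref{nopole}. This proves nefness.

Next let $Y'$ be a component of a stable set, of dimension $n>0$. We show that $\omega^n\cdot\bar Y'>0$ by induction on $n$. The union $Y$ of the Hecke translates of $Y'$ is stable. The product of the Hasse invariants of its generic stratum is a section of a power of $\omega$, regular on the normalization of $\bar Y'$. By Lemma \ref{raynaud} it vanishes somewhere on $Y$, and hence on $Y'$. Its zero locus in $Y$ is stable of pure dimension $n-1$. By induction this locus contributes positively to $\omega^n\cdot\bar Y'$. The zeros on the boundary contribute nonnegatively, as $\omega$ is nef.

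Finally let $Y'\subset\sS_k$ be any subvariety. The closure of its Hecke orbit is stable, so $\omega$ is big on its components. It is then big on all their subvarieties not contained in a certain nowhere dense closed subset. Some Hecke translate of $Y'$ is such a subvariety, so $\omega$ is big on $\bar Y'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}
It remains to show that $\bar\sS$ is projective. Extend an ample line bundle on $\bar S$ to a line bundle $\mathcal L$ on $\bar\sS$. We claim that on each subvariety $Y\subset\bar\sS_k$, the bundle $\mathcal L\otimes\omega^n$ is big for $n\gg0$. If $Y$ meets $\sS_k$, this follows from Proposition \ref{big}.

Otherwise the generic point of $Y$ lies in a stratum $\sZ$. The cones containing $\sigma$ compactify $\sZ$ to a bundle $\sZ'$ of projective toric varieties over $\mathscr A$, which maps to $\bar\sS$ by (M).

Consider the fiber of $\sZ'$ over a $W$-point of $\sS_h$. Under the torus action, every curve in a geometric fiber degenerates to a sum of toric curves and of curves in the fixed sections, which are abelian varieties. Nefness on both kinds of curve is preserved under specialization. So nefness on the whole fiber is preserved, and hence so is ampleness, as the fiber is projective over $W$. Thus $\mathcal L$ is ample on $\sZ'$ relative to $\sS_h$.

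Moreover $\omega$ is pulled back from a big class on the image of $Y$ in $\bar\sS_h$, by Proposition \ref{big} for $G_h$. These two facts prove the claim.

A bundle that is big on $Y$ is big on all subvarieties not contained in some proper closed subset of $Y$, and $\omega$ is nef. So by noetherian induction a single $n$ works for all $Y$. The Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol} shows that $\mathcal L\otimes\omega^n$ is ample on $\bar\sS_k$, and hence on $\bar\sS$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Overconvergence and compatibility are Proposition \ref{compat}. Its proof shows that, on a dense open subset, the overconvergent isocrystal is realized by the automorphic connection. That connection extends over $\bar S$ with logarithmic poles and nilpotent residues. So the isocrystal has unipotent monodromy along each component of $\sD_\kappa$ \cite[\S\S3.6, 4.4]{Ked07}. By \cite[Theorem 6.4.5]{Ked07} it extends to a convergent logarithmic isocrystal with nilpotent residues. The extension is unique and functorial, so the Frobenius structure and the tensor structure extend as well. \qed

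\end{document}
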